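# Entropy and Relaxation of a Nonequilibrium Steady State from its Pair Correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in dimensions $d\le 3$, the long range pair correlations of the boundary driven symmetric exclusion process asymptotically determine its entire microscopic law. For arbitrary reservoir densities in $(0,1)$, this yields (a) the finite correction to the entropy proposed by Derrida, Lebowitz and Speer [6] and (b) the profile of the total variation cutoff. For $d\ge4$ the entropy correction is shown to diverge. The proofs combine correlation estimates that parallel Sewell's scheme for steady state fluctuations [21] with two inequalities for strongly Rayleigh measures.

## 1. Introduction

A diffusive system between unequal reservoirs has weak correlations that extend across the whole sample. Spohn [22] computed them for the symmetric exclusion process, and central limit theorems for smoothed densities are now known for this and other models out of equilibrium [18,16,19,5]. Such theorems concern finitely many linear observables. They leave open two problems that depend on the probabilities of individual configurations.

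The first concerns the Gibbs–Shannon entropy. Bahadoran [1] proved that its extensive part is that of local equilibrium. For the one-dimensional exclusion process, Derrida, Lebowitz and Speer [6] argued from a formal expansion that the remainder converges, and that its limit is the one for a Gaussian field with the same covariance. We know of no proof. The relative entropy method of Jara and Menezes [16] gives, in related settings, upper bounds of orders $1$, $\log N$ and $N$ for samples of side $N$ in dimensions 1, 2 and 3, but it does not give limits.

The second concerns the approach to the steady state in total variation, studied in [11]. Lacoin [17] found the cutoff profile on a ring. For equal reservoir densities, Gonçalves, Jara, Marinho and Menezes [13] found it on a segment for product initial states, and Salez [20] characterised cutoff on general networks. For unequal densities, Tran [23] proved cutoff on the segment. An approach to profiles through the slowest Fourier modes was put forward in the preprint [4]. We shall see that, out of equilibrium, the slowest mode alone does not determine the distance.

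Our analysis of the correlations parallels Sewell's idea [21] that three properties fix the fluctuations of a steady state. *Regression* says that correlations obey the linearised diffusion equation at distinct points. *Local equilibrium* determines the source at coincident points. *Chaoticity* makes the field Gaussian. We prove versions of these properties for correlations of every order, in a norm strong enough to reconstruct the measure. The results are that

(a) for $d\le3$ the entropy correction converges to the Gaussian value, which proves the formula of [6] and extends it to two and three dimensions, while for $d\ge4$ it diverges; and

(b) for $d\le3$ the distance to the steady state, from arbitrary initial configurations, has an explicit error function profile that involves the inverse of the long range covariance.

Neither result requires the density gradient to be small.

The structural input is the strong Rayleigh property of Borcea, Brändén and Liggett [2]. Its use for central limit theorems is established practice [12], and Salez [20] used negative dependence for $L^2$ mixing estimates. Our Lemma draws on the connection between stable polynomials, matrix scaling and permanents developed by Gurvits [14]. Proposition 2 uses Eldan's stochastic localisation [8], which was applied to Rayleigh measures in [9].

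## 2. The Model

*The Particle Picture.* Let $\Lambda=\{1,\dots,N-1\}\times(\mathbb Z/N\mathbb Z)^{d-1}$ and fix $\alpha,\beta\in(0,1)$. Configurations are elements $\eta$ of $\{0,1\}^\Lambda$. The values at the ends of each nearest neighbour edge $x\sim y$ are exchanged at rate 1. Each site with $x_1=1$ is refreshed at rate 1 by a Bernoulli variable of mean $\alpha$, and each site with $x_1=N-1$ by one of mean $\beta$.

We write $\mu_N$ for the stationary law and $\mu^\zeta_{N,t}$ for the law at time $t$ starting from $\zeta$. On $\Omega=(0,1)\times(\mathbb R/\mathbb Z)^{d-1}$ put

$$\rho(u)=\alpha+(\beta-\alpha)u_1,\qquad \chi=\rho(1-\rho).$$

The stationary mean of $\eta_x$ is $\rho_x=\rho(x/N)$. The local equilibrium state $\nu_N$ is the product measure with these means. The entropy $S(\mu)=-\sum_\eta\mu(\eta)\log\mu(\eta)$ therefore satisfies

$$S(\mu_N)-S(\nu_N)=-H(\mu_N|\nu_N),\tag{1}$$

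where $H$ is the relative entropy. Constants $c,C$ never depend on $N$ or $\zeta$.

*The Gaussian Picture.* Let $\xi$ be white noise on $\Omega$ and let $I_k$ be its multiple Wiener–Itô integrals [15]. We identify Hilbert–Schmidt operators with their kernels. By a *Gaussian density* we mean a random variable of mean 1 of the form

$$F={\rm const.}\exp\bigl(I_1(h)-\tfrac12I_2(U)\bigr),\tag{2}$$

with $h\in L^2(\Omega)$ and $U\ge0$ Hilbert–Schmidt. It is the density of the Gaussian law with covariance $1-K$ and mean $m$, where

$$K=U(1+U)^{-1},\qquad m=(1-K)h.$$

It is square integrable, so $F=\sum_kI_k(q^{(k)})/k!$. The symmetric *kernels* $q^{(k)}$ are determined by

$$\sum_k\frac{\tau^k}{k!}\langle q^{(k)},\varphi^{\otimes k}\rangle=\exp\bigl(\tau\langle m,\varphi\rangle-\tfrac12\tau^2\langle\varphi,K\varphi\rangle\bigr).\tag{3}$$

Let $\Delta$ be the Dirichlet Laplacian of $\Omega$. The macroscopic covariance of our model [22,21] is

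$$W=\chi-(\beta-\alpha)^2(-\Delta)^{-1}=\chi^{1/2}(1-K_*)\chi^{1/2},\qquad K_*=(\beta-\alpha)^2\chi^{-1/2}(-\Delta)^{-1}\chi^{-1/2}.\tag{4}$$

The operator $K_*$ is Hilbert–Schmidt for $d\le3$. Moreover $0\le K_*\le\frac12$. Indeed $-\Delta\chi=2(\beta-\alpha)^2$ pointwise, so for $\varphi$ vanishing on $\partial\Omega$,

$$\int|\nabla\varphi|^2-2(\beta-\alpha)^2\int\varphi^2/\chi=\int\chi^2|\nabla(\varphi/\chi)|^2\ge0 .$$

For $d\le3$ we put $U_*=K_*(1-K_*)^{-1}$, and denote by $F_m$ the Gaussian density with covariance $1-K_*$ and mean $m$.

*Comparison of the Two Pictures.* Set $\omega_x=(\eta_x-\rho_x)/\chi(x/N)^{1/2}$ and $\omega_A=\prod_{x\in A}\omega_x$. The $\omega_A$ form an orthonormal basis of $L^2(\nu_N)$. Hence any law $P$ has the density

$$dP/d\nu_N=\sum_Av(A)\omega_A,\qquad v(A)=E_P\,\omega_A .$$

Assign to $x$ the cell $x/N+[0,1/N)^d$. The *kernel* $v^{(k)}(u_1,\dots,u_k)$ of $P$ equals $N^{dk/2}v(A)$ if the $u_i$ lie in the cells of $k$ distinct sites forming the set $A$, and equals zero otherwise. Thus $\|v^{(k)}\|_2^2=k!\sum_{|A|=k}v(A)^2$.

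For $g\in L^2(\Omega^k)$, with cell averages $\bar g$, define

$$I^N_k(g)=N^{-dk/2}\sum_{x^1,\dots,x^k\ {\rm distinct}}\bar g(x^1,\dots,x^k)\,\omega_{x^1}\cdots\omega_{x^k}.$$

Then $E_{\nu_N}I^N_k(g)^2\le k!\|g\|_2^2$ and $dP/d\nu_N=\sum_kI_k^N(v^{(k)})/k!$.

Divide $\Omega$ into $M$ equal slabs $\Omega_j$ according to the value of $u_1$, and let $\Lambda_j=\{x:x/N\in\Omega_j\}$. The union of the cells of $\Lambda_j$ differs from $\Omega_j$ by a set of vanishing measure, which does not affect $L^2$ limits.

We apply the central limit theorem and Skorokhod's representation in each slab separately. This realises samples of all the $\nu_N$, together with $\xi$, on one probability space. The families of variables belonging to different slabs are independent, and

$$I^N_k(g)\to I_k(g)\quad\hbox{in mean square, for all }k\hbox{ and }g.\tag{5}$$

To see this, arrange almost sure convergence of $I_1^N$ on indicators of rational boxes. All moments are bounded, so (5) holds for tensor products of indicators of boxes with disjoint closures. These span a dense subspace, and the norm bound gives the general case (compare [3]). The same density argument covers Hilbert space valued $g$. We call this construction the *$M$-slab coupling*.

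## 3. Control of a Measure by its Pair Correlations

*Strongly Rayleigh Measures.* A law on $\{0,1\}^\Lambda$ is strongly Rayleigh (SR) if $E\prod_xw_x^{\eta_x}\ne0$ whenever all ${\rm Im}\,w_x>0$. We use the following results of [2].

- Product measures are SR, and distinct coordinates of an SR measure have nonpositive covariance.
- The class is closed under limits, marginals, conditioning on the values of coordinates, and tilting by $\exp\sum h_x\eta_x$.
- Every convex combination of an SR measure and its image under a transposition of sites is SR.

Refreshing one site with some probability acts on $w_x$ by a Möbius map of the upper half plane, up to a nonvanishing factor. So, by the Trotter formula, $\mu^\zeta_{N,t}$ and $\mu_N$ are SR (see also [24]). This remains true for reservoir densities 0 and 1.

**Lemma.** *Let $P$ be SR, let $\omega_x=(\eta_x-a_x)/s_x$ with arbitrary $a_x\in\mathbb R$ and $s_x>0$, and let $v(A)=E_P\omega_A$. Define a matrix with nonnegative entries by*

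$$B_{xx}=v(\{x\})^2,\qquad B_{xy}=-{\rm Cov}(\omega_x,\omega_y)\quad(x\ne y).$$

*Then, with $B_A$ its restriction to $A\times A$,*

$$v(A)^2\le e^{|A|}\,{\rm per}\,B_A.\tag{6}$$

*Consequently, if $T$ is diagonal with entries $t_x>0$ and $D=e\,T^{1/2}BT^{1/2}$ has operator norm less than 1, then*

$$\sum_Av(A)^2\prod_{x\in A}t_x\le\exp\Bigl({\rm tr}\,D+\frac{\|D\|_{HS}^2}{1-\|D\|}\Bigr).\tag{7}$$

**Proof of Lemma.** If ${\rm Im}\,z>0$, the value of $1+z\omega_x$ at $\eta_x=0$ is nonzero, and the ratio of its values at $\eta_x=1$ and $\eta_x=0$ has positive imaginary part. So for $r_x>0$ and $k=|A|$ the following real polynomial has only real zeros:

$$E_P\prod_{x\in A}(1+\tau r_x\omega_x)=\prod_{i=1}^k(1+\tau\theta_i),\qquad\theta_i\in\mathbb R.\tag{8}$$

Comparison of coefficients gives

$$\sum_i\theta_i=\sum_xr_xv(\{x\}),\qquad\sum_i\theta_i^2=\langle r,B_Ar\rangle,\qquad\prod_i\theta_i=v(A)\prod_xr_x.\tag{9}$$

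Obtain $B'$ by adding $\epsilon>0$ to every entry of $B_A$, and choose $r$ to minimise $\frac12\langle r,B'r\rangle-\sum\log r_x$. The minimum is attained, and at it the matrix $(r_xB'_{xy}r_y)$ is doubly stochastic. Hence $\sum\theta_i^2\le k$, and the arithmetic–geometric mean inequality gives $v(A)^2\prod r_x^2\le1$.

By the Egorychev–Falikman theorem [7,10], a doubly stochastic $k\times k$ matrix has permanent at least $k!/k^k\ge e^{-k}$. Thus ${\rm per}\,B'\prod r_x^2\ge e^{-k}$. Letting $\epsilon\to0$ proves (6).

By (6), the left side of (7) is at most $\sum_A{\rm per}\,D_A$. This is a sum of nonnegative weights over families of disjoint cycles. Dropping disjointness bounds it by $\exp\sum_{n\ge1}{\rm tr}(D^n)/n$. Finally, ${\rm tr}\,D^n\le\|D\|^{n-2}\|D\|_{HS}^2$ for $n\ge2$. ∎

*From Kernels to Probabilities.* We return to the normalisation of $\omega_x$ in Section 2.

**Proposition 1.** *Let $P_N$ be SR laws whose kernels converge in $L^2(\Omega^k)$, for each fixed $k$, to those of a Gaussian density $F$. Then, in the $M$-slab coupling with $M$ large enough in terms of $U$,*

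$$E\,|dP_N/d\nu_N-F|\to0 .$$

**Comment.** No uniformity in $k$ is assumed. Inequality (7) supplies it when $K$ is small, and we reach the general case by revealing one thin slab at a time.

**Proof of Proposition 1.** Let $\Pi_j$ be multiplication by the indicator of $\Omega_j$. As $U$ has a square integrable kernel, for large $M$ we have

$$\|\Pi_jU\Pi_j\|\le1/10\quad\hbox{for every }j.\tag{10}$$

We prove the assertion for laws and Gaussian densities on any union of slabs, subject to (10), and along any sequence of values of $N$. The argument is by induction on the number of slabs, the case of none being trivial. Call the first slab $\Omega_1$, the union of the others $\Omega'$, and the corresponding sets of sites $\Lambda_1,\Lambda'$.

By (3), $q^{(1)}=m$ and $q^{(2)}=m\otimes m-K$. Convergence of the first two kernels therefore gives three facts:

- ${\rm tr}\,B\to\|m\|^2$;
- $\max_xB_{xx}\to0$;
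- the step kernel $N^dB_{xy}1_{x\ne y}$ tends to $K$ in $L^2$.

Take $t_x=2$ on $\Lambda_1$ and $t_x=1/10$ on $\Lambda'$. Since $0\le K\le U$ and $K\le1$,

$$\limsup\|D\|\le e\bigl(2\|\Pi_1K\Pi_1\|+\tfrac1{10}\|K\|\bigr)\le3e/10<1.$$

Thus (7) gives, for large $N$,

$$\sum_{A\subset\Lambda'}\ \sum_{A_1\subset\Lambda_1}10^{-|A|}2^{|A_1|}v(A\cup A_1)^2\le C.\tag{11}$$

Let $f_{N,1}$ be the density of the marginal of $P_N$ on $\Lambda_1$. For $A\subset\Lambda'$,

$$f_{N,1}\,E_{P_N}(\omega_A|\eta_{\Lambda_1})=\sum_{A_1\subset\Lambda_1}v(A\cup A_1)\omega_{A_1}.\tag{12}$$

For fixed $k=|A|$, regard (12) as defining a random kernel in $L^2(\Omega^k)$. The part with $|A_1|=l$ is obtained by applying $I^N_l/l!$ to $l$ of the variables of $v^{(k+l)}$, restricted to the first slab. By (5) and the hypothesis, it converges in mean square to the corresponding integral of $q^{(k+l)}$. By (11), the parts with $l>L$ have total mean square norm at most $Ck!\,10^k2^{-L}$.

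The random kernel (12) therefore converges in mean square to the $k$-th kernel of $F(\xi_1,\cdot)$, where $\xi_1$ is the noise in $\Omega_1$. For $k=0$ this says that $f_{N,1}\to E(F|\xi_1)$, which is strictly positive.

Given any subsequence, choose a further one along which these convergences hold almost surely for all $k$. For almost every realisation of the first slab, the conditional laws on $\Lambda'$ are then eventually defined and SR. Their kernels tend to those of $F(\xi_1,\cdot)/E(F|\xi_1)$.

By (2), this last function is a Gaussian density on $\Omega'$. Its quadratic part is the restriction of $U$, so (10) persists. Its linear part is the restriction of $h-U\xi_1$, which lies in $L^2$ almost surely because $U$ is Hilbert–Schmidt. The remaining slabs are independent of the first, so the induction hypothesis applies to each such realisation.

Multiplying the conditional density by $f_{N,1}$ shows that $dP_N/d\nu_N\to F$ in probability along the chosen subsequence, and hence along the whole sequence. All these variables are nonnegative with mean 1, so the convergence holds in $L^1$. ∎

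*An Entropy Inequality.* Convergence in $L^1$ does not control the contribution of rare configurations to the entropy. The next result does.

**Proposition 2.** *Let $\sigma$ have an SR law on any finite set of sites. Obtain $\eta$ by flipping its coordinates independently with probability $a\in(0,\frac12)$. Let $\mu$ be the law of $\eta$, let $\nu$ be the product of its marginals, and put $V=\sum_{x\ne y}{\rm Cov}(\eta_x,\eta_y)^2$. Then, with $C$ depending only on $a$,*

$$4V\le H(\mu|\nu)\le CV,\qquad E_\mu\bigl(\log(d\mu/d\nu)\bigr)^2\le C(V+V^2).\tag{13}$$

**Comment.** Flipping commutes with exchanges, and converts a reservoir of density $\alpha'$ into one of density $a+(1-2a)\alpha'$. Hence (13) applies to $\mu_N$ whenever $\alpha,\beta\in[a,1-a]$. It applies equally to symmetric exclusion on any finite network, at any time, if the initial law is a product and all initial and reservoir densities lie in $[a,1-a]$.

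**Proof of Proposition 2.** Write $b_{xy}=-{\rm Cov}(\eta_x,\eta_y)=-(1-2a)^2{\rm Cov}(\sigma_x,\sigma_y)\ge0$ for $x\ne y$, and $V_x=\sum_{y\ne x}b_{xy}^2$. Order the sites and put $p_x=E(\eta_x|\eta_y,\ y<x)$. We first prove that

$$E(p_x-Ep_x)^4\le CV_x^2.\tag{14}$$

Fix $x$. In this step $y$ and $z$ range over the other sites. Observe $Y_y(t)=t\sigma_y+Z_y(t)$, where the $Z_y$ are independent Brownian motions. The conditional law of $\sigma$ given the observations up to time $t$ is its original law tilted by $\exp\sum_y(Y_y(t)-t/2)\sigma_y$. It is therefore SR. Its expectations obey the filtering equation

$$d\langle g\rangle_t=\sum_z{\rm Cov}_t(g,\sigma_z)\,d\tilde Z_z,$$

where the innovations $\tilde Z_z$ are independent Brownian motions.

Let $c_y={\rm Cov}_t(\sigma_x,\sigma_y)$ and $R=\sum_yc_y^2$. Let $\kappa_{yz}$ be the conditional third central moment of $\sigma_x,\sigma_y,\sigma_z$. Itô's formula gives

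$$d\langle\sigma_x\rangle_t=\sum_zc_z\,d\tilde Z_z,\qquad dc_y=\sum_z\kappa_{yz}\,d\tilde Z_z-\sum_z{\rm Cov}_t(\sigma_y,\sigma_z)c_z\,dt.$$

We have $\kappa_{yy}=(1-2\langle\sigma_y\rangle_t)c_y$. For $y\ne z$, apply (6) with centring at the conditional means to get

$$\kappa_{yz}^2\le2e^3|c_y||c_z||{\rm Cov}_t(\sigma_y,\sigma_z)|.$$

The covariances between distinct sites are nonpositive, and ${\rm Var}_t\bigl(\sum|c_y|\sigma_y\bigr)\ge0$. Hence

$$\sum_{y\ne z}|c_y||c_z||{\rm Cov}_t(\sigma_y,\sigma_z)|\le R/4,$$

and so $\sum_{y,z}\kappa_{yz}^2\le12R$.

A covariance matrix is nonnegative definite, so the drift of $R$ is at most $12R$. The rate of its quadratic variation is at most $48R^2$. All processes here are bounded, and Gronwall's inequality gives $ER(t)^2\le e^{72t}R(0)^2$. By the Burkholder–Davis–Gundy inequality,

$$E(\langle\sigma_x\rangle_t-E\sigma_x)^4\le Ct^2e^{72t}R(0)^2.$$

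Choose $t$ so that $Z_y(t)>t/2$ has probability $a$. We may then realise $\eta_y$, for $y\neq x$, as the indicator of $Y_y(t)>t/2$. Since $p_x=a+(1-2a)E(\sigma_x|\eta_y,\ y<x)$, Jensen's inequality proves (14).

Now write $\log(d\mu/d\nu)=\sum_x\ell_x$, where

$$\ell_x=\eta_x\log\frac{p_x}{Ep_x}+(1-\eta_x)\log\frac{1-p_x}{1-Ep_x},$$

and let $k_x=E(\ell_x|\eta_y,\ y<x)$. Since $p_x\in[a,1-a]$,

$$|\ell_x|\le C|p_x-Ep_x|,\qquad2(p_x-Ep_x)^2\le k_x\le C(p_x-Ep_x)^2.$$

By (14), $\|\sum k_x\|_{L^2(\mu)}\le CV$, and the martingale $\sum(\ell_x-k_x)$ has variance at most $CV$. This gives both upper bounds.

For the lower bound, let $X=\sum_{y<x}b_{xy}\eta_y$. Then ${\rm Cov}(p_x,X)=-\sum_{y<x}b_{xy}^2$, while negative correlation gives ${\rm Var}\,X\le\frac14\sum_{y<x}b_{xy}^2$. Thus ${\rm Var}\,p_x\ge4\sum_{y<x}b_{xy}^2$, and $H(\mu|\nu)=\sum Ek_x\ge4V$. ∎

## 4. The Correlations of the Exclusion Process

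Let $\Delta_N$ be the lattice Laplacian on $\Lambda$, with zero boundary values at $x_1=0,N$, and let $G=(-\Delta_N)^{-1}$. In every dimension $G\le N$. For $x\ne y$, the standard random walk bounds are $G(x,y)\le C\log(CN/|x-y|)$ for $d=2$ and $G(x,y)\le C/|x-y|$ for $d=3$. Hence

$$N^{d-2}G(x,y)\le C(|x-y|/N)^{-(d-1)/2}\qquad(d\le3,\ x\ne y).\tag{15}$$

The function $|u-u'|^{-(d-1)/2}$ is square integrable on $\Omega^2$.

*The Source of the Pair Correlations.* Let $\rho_t(x)$ be the mean of $\eta_x$ under $\mu^\zeta_{N,t}$, so that $\rho_t-\rho=e^{t\Delta_N}(\zeta-\rho)$. Put $b_t(x,y)=-{\rm Cov}(\eta_x,\eta_y)$ for $x\ne y$, and write $b$ for its stationary value. Applying the generator to $\eta_x\eta_y$ gives

$$\partial_tb_t=L_2b_t+1_{x\sim y}\bigl(\rho_t(x)-\rho_t(y)\bigr)^2.\tag{16}$$

Here $L_2$ generates two exclusion particles and kills the pair when either reaches a reservoir.

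Since $G$ is harmonic off the diagonal,

$$-L_2G(x,y)=1_{x\sim y}\bigl(G(x,x)+G(y,y)-2G(x,y)\bigr)\ge\frac{1_{x\sim y}}{2d}.$$

The inequality follows from the Cauchy–Schwarz bound

$$1=\langle\delta_x-\delta_y,\delta_x\rangle^2\le\langle\delta_x-\delta_y,G(\delta_x-\delta_y)\rangle\,\langle\delta_x,-\Delta_N\delta_x\rangle.$$

Therefore

$$\int_0^\infty e^{tL_2}1_{x\sim y}\,dt\le2dG,\qquad0\le b\le2d(\beta-\alpha)^2N^{-2}G\le C/N.\tag{17}$$

*Local Equilibrium.* Let $\varphi,\psi$ belong to the real trigonometric eigenbasis of $-\Delta$, with eigenvalues $\lambda_\varphi,\lambda_\psi$. Their lattice restrictions $\varphi_x=\varphi(x/N)$ are eigenvectors of $-\Delta_N$, with eigenvalues $\lambda^N_\varphi\sim N^{-2}\lambda_\varphi$. Setting $b(x,x)=0$ and testing the stationary form of (16), we obtain

$$(\lambda_\varphi^N+\lambda_\psi^N)\sum_{x,y}\varphi_xb(x,y)\psi_y=\sum_{{\rm edges}\ \{x,y\}}\Bigl[(\rho_x-\rho_y)^2(\varphi_x\psi_y+\varphi_y\psi_x)-2b(x,y)(\varphi_x-\varphi_y)(\psi_x-\psi_y)\Bigr].$$

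By (17), the terms containing $b$ on the right sum to $O(N^{d-3})$. The others are the lattice form of Sewell's contact source. So in every dimension

$$N^{-d}\sum_{x,y}\varphi_xb(x,y)\psi_y\to(\beta-\alpha)^2\langle\varphi,(-\Delta)^{-1}\psi\rangle.\tag{18}$$

For $d\le3$, (15) and (17) bound the step kernel $N^db$ in $L^2(\Omega^2)$. It therefore converges weakly to $(\beta-\alpha)^2(-\Delta)^{-1}$.

*Loss of the Initial Condition.* For $t\ge N^2$, the eigenfunction expansion gives

$$e^{t\Delta_N}(x,y)\le CN^{-d}e^{-ct/N^2},\qquad|\nabla(\rho_t-\rho)|\le CN^{-1}e^{-ct/N^2}.$$

Negative correlation, applied to two particles with empty reservoirs, bounds the entries of $e^{tL_2}$ by $4\max_{x,y}e^{t\Delta_N}(x,y)^2$. Also $\sum_{x\ne y}b_t(x,y)\le N^d/4$, because ${\rm Var}\sum\eta_x\ge0$, and the same holds for $b$.

Apply Duhamel's formula to $b_t-b$ on $[t/2,t]$, and use (17) for the source term. This gives

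$$|b_t-b|\le Ce^{-ct/N^2}\bigl(N^{-d}+N^{-2}G\bigr)\qquad(t\ge2N^2).\tag{19}$$

Define

$$\psi_1(u)=\sqrt2\sin\pi u_1,\qquad\gamma_N(\zeta)=N^{-d}\sum_x(\zeta_x-\rho_x)\psi_1(x/N),\qquad t_N(s)=N^2\Bigl(\frac{d\log N}{2\pi^2}+s\Bigr).$$

The lowest eigenvalue of $-\Delta_N$ is $\pi^2N^{-2}+O(N^{-4})$. It is simple, and separated from the others by at least $cN^{-2}$. Hence

$$N^{d/2}\bigl(\rho_{t_N(s)}(x)-\rho_x\bigr)=\gamma_N(\zeta)e^{-\pi^2s}\psi_1(x/N)+o(1),\tag{20}$$

uniformly in $x$, in $\zeta$ and in bounded $s$.

**Proposition 3.** *Let $d\le3$. The kernels of $\mu_N$ converge in $L^2$ to those of $F_0$. If $\gamma_N(\zeta_N)\to\gamma$, the kernels of $\mu^{\zeta_N}_{N,t_N(s)}$ converge in $L^2$ to those of $F_m$, where $m=\gamma e^{-\pi^2s}\chi^{-1/2}\psi_1$.*

**Proof of Proposition 3.** We treat both cases together and fix $k$.

*Domination.* By (6), (15), (17), (19) and (20),

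$$|v^{(k)}(u_1,\dots,u_k)|^2\le C_k\sum_{g\in S_k}\ \prod_{i:\,g(i)\ne i}|u_i-u_{g(i)}|^{-(d-1)/2},\tag{21}$$

where $S_k$ is the permutation group. This holds throughout the time interval $[t_N(s-1),t_N(s)]$. The right side is integrable, since the integral over a cycle of length $n\ge2$ is at most the $n$-th power of the Hilbert–Schmidt norm of $|u-u'|^{-(d-1)/2}$.

*Regression.* When no two of the sites $x^1,\dots,x^k$ are equal or adjacent, no transition affects two of them. So $E\prod_i(\eta_{x^i}-\rho_{x^i})$ there solves the lattice heat equation in $dk$ dimensions.

If a solution is bounded by 1 on a cylinder of radius $r$ and duration $r^2$, its lattice gradient at the centre, at the final time, is at most $C/r$. This standard estimate follows by mirror coupling of walks from adjacent points.

On compact sets of distinct interior points, we apply it with $r$ a small multiple of $N$ and with the bound (21). It shows that the values of $v^{(k)}$ on adjacent cells differ by $O(1/N)$. The Arzelà–Ascoli theorem and dominated convergence now show that the sequence $v^{(k)}$ is precompact in $L^2(\Omega^k)$.

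*Gaussian Character.* Let $\varphi>0$ be continuous on $\bar\Omega$, and use (8) with $A=\Lambda$ and $r_x=N^{-d/2}\bar\varphi(x)$. The polynomial is then

$$\sum_k\frac{\tau^k}{k!}\langle v^{(k)},\varphi^{\otimes k}\rangle=\prod_i(1+\tau\theta_i).$$

For real $|\tau|\le cN^{d/2}$ every factor $1+\tau r_x\omega_x$ is positive, so the polynomial does not vanish. All its zeros are real, so $\max|\theta_i|\le CN^{-d/2}$. By (9) and (18)–(20),

$$\sum\theta_i\to\langle m,\varphi\rangle,\qquad\sum\theta_i^2\to\langle\varphi,K_*\varphi\rangle.$$

The polynomial therefore converges, locally uniformly in $\tau\in\mathbb C$, to the right side of (3) with $K=K_*$. Its coefficients converge as well. The tensors $\varphi^{\otimes k}$ span a dense subspace of the symmetric functions in $L^2(\Omega^k)$. Hence the only limit point of $v^{(k)}$ is the $k$-th kernel of $F_m$. ∎

## 5. Entropy and Relaxation

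**Theorem 1.** *Let $\alpha,\beta\in(0,1)$ and $d\le3$, and let $\kappa_j$ be the eigenvalues of $K_*$. Then*

$$\lim_{N\to\infty}\bigl[S(\mu_N)-S(\nu_N)\bigr]=\frac12\sum_j\bigl[\log(1-\kappa_j)+\kappa_j\bigr].\tag{22}$$

*Moreover, in probability under both $\mu_N$ and $\nu_N$,*

$$\log\frac{\mu_N(\eta)}{\nu_N(\eta)}+\frac1{2N^d}\sum_{x\ne y}\bar U_*(x,y)\,\omega_x\omega_y\ \longrightarrow\ -\frac12\sum_j\Bigl[\log(1-\kappa_j)+\frac{\kappa_j}{1-\kappa_j}\Bigr].\tag{23}$$

*If $d\ge4$ and $\alpha\ne\beta$, then $S(\mu_N)-S(\nu_N)\to-\infty$.*

**Theorem 2.** *Let $\alpha,\beta\in(0,1)$, $d\le3$ and $s\in\mathbb R$, and put $\Theta=\langle\psi_1,W^{-1}\psi_1\rangle^{1/2}$. If $\gamma_N(\zeta_N)\to\gamma$, then*

$$\bigl\|\mu^{\zeta_N}_{N,t_N(s)}-\mu_N\bigr\|_{TV}\to{\rm erf}\Bigl(\frac{|\gamma|\,\Theta\,e^{-\pi^2s}}{2\sqrt2}\Bigr).\tag{24}$$

*In particular,*

$$\max_\zeta\bigl\|\mu^{\zeta}_{N,t_N(s)}-\mu_N\bigr\|_{TV}\to{\rm erf}\Bigl(\frac{\max(\alpha+\beta,\,2-\alpha-\beta)}{2\pi}\,\Theta\,e^{-\pi^2s}\Bigr).\tag{25}$$

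**Comments.** (1) For $d=1$, (22) is the Gaussian correction proposed in [6]. Formula (23) says that, on typical configurations, the steady state is local equilibrium modified by an explicit long range pair potential. The error in the total log-probability tends to zero.

(2) Observation of the slowest mode alone would give (24) with $\Theta^2$ replaced by $1/\langle\psi_1,W\psi_1\rangle$. When $\alpha\ne\beta$ this is strictly smaller, because $W\psi_1=(\chi-(\beta-\alpha)^2/\pi^2)\psi_1$ is not proportional to $\psi_1$. Neglect of the long range correlations would give $\int\psi_1^2/\chi$, which is also strictly smaller than $\Theta^2$.

**Proof of Theorem 1.** Let $d\le3$ and $f_N=d\mu_N/d\nu_N$. By Propositions 1 and 3, $f_N\to F_0$ in $L^1$ in a slab coupling. Diagonalising $K_*$ shows that $\log F_0+\frac12I_2(U_*)$ is the constant on the right of (23). Together with (5), this proves (23) under $\nu_N$. The $f_N$ are uniformly integrable, so it also holds under $\mu_N$.

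By (15) and (17), $V=\sum_{x\ne y}b(x,y)^2$ is bounded. Proposition 2 then bounds $Ef_N(\log f_N)^2$, so $f_N\log f_N$ is uniformly integrable. Consequently

$$H(\mu_N|\nu_N)\to EF_0\log F_0=-\frac12\sum_j\bigl[\log(1-\kappa_j)+\kappa_j\bigr],$$

and (1) gives (22).

In any dimension, apply Bessel's inequality to finitely many lattice eigenvectors and use (18). Letting their number grow gives

$$\liminf V\ge(\beta-\alpha)^4\sum_\varphi\lambda_\varphi^{-2}.$$

This series diverges for $d\ge4$. The lower bound in (13) proves the last assertion. ∎

**Proof of Theorem 2.** The densities $F_m$ and $F_0$ have the same quadratic part, so one slab coupling serves for both. By Propositions 1 and 3, the distance in (24) tends to $\frac12E|F_m-F_0|$. This is the distance between two Gaussian laws with a common covariance, and equals

$${\rm erf}\Bigl(\frac{\|(1-K_*)^{-1/2}m\|}{2\sqrt2}\Bigr).$$

By (4), $\|(1-K_*)^{-1/2}m\|=|\gamma|\Theta e^{-\pi^2s}$. This proves (24), and the argument applies equally along subsequences.

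Since $\psi_1>0$, the extremes of $\gamma_N$ occur at the empty and full configurations. Their limits are $-\sqrt2(\alpha+\beta)/\pi$ and $\sqrt2(2-\alpha-\beta)/\pi$. These two configurations give the lower bound in (25). For the upper bound, take maximising configurations and apply (24) along subsequences on which $\gamma_N$ converges. ∎

## 6. Concluding Remarks

For $d\le3$, the covariance produced by regression and local equilibrium determines the probabilities of typical configurations, the entropy up to a vanishing error, and the shape of the cutoff. The restriction on dimension in Theorem 1 is sharp, and coincides with the condition that the long range part of the covariance be Hilbert–Schmidt.

Propositions 1 and 2 make no reference to a dynamics, so they are available for other strongly Rayleigh measures. We have not treated reservoir densities 0 or 1, or the cutoff profile for $d\ge4$. Lattice gases without the strong Rayleigh property would need a substitute for inequality (6), on which both propositions rest.
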